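\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\VMT}{{\rm VMT}}
\newcommand{\MT}{{\rm MT}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\renewcommand{\phi}{\varphi}
\renewcommand{\subset}{\subseteq}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Extremal geometry of martingale optimal transports]{Extremal geometry of vectorial martingale optimal transports with marginals of any dimension}
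\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\emph{Vectorial Martingale Optimal Transport} (VMOT) seeks the extreme prices of a multi-asset option among all martingales with prescribed marginals. Lim proved that, for one-dimensional marginals and a smooth strictly convex norm as cost, optimal martingales spread mass onto the extreme points of convex sets. We prove this when joint laws are prescribed for disjoint groups of assets of arbitrary sizes, assuming only that the initial laws have densities. The case of a single group settles the extreme point conjecture of Ghoussoub, Kim and Lim in every dimension. For the maximization problem we allow every strictly convex norm, and for the minimization problem we show that smoothness cannot be dropped.

The proof rests on a first order optimality condition for general costs, which requires neither irreducibility nor dual attainment. The same method shows that an absolutely continuous initial law has absolutely continuous conditional measures on the irreducible components of De March and Touzi.
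\end{abstract}

\maketitle

\section{Introduction}

\emph{Martingale Optimal Transport} (MOT) determines the range of arbitrage-free prices of an option when the market reveals the laws of the underlying prices at two maturities, but not their joint dynamics \cite{BHP,HN}. With several assets, one must decide how much is revealed. Ghoussoub, Kim and Lim \cite{GKL} prescribe the joint law of all assets at each maturity. In the \emph{vectorial} problem (VMOT) of Lim \cite{Lim}, only the law of each single asset is prescribed. We treat both at once by dividing the assets into groups.

Write $\R^d=\R^{d_1}\times\dots\times\R^{d_k}$ and $x=(x_1,\dots,x_k)$ with $x_i\in\R^{d_i}$. Given probability measures $\mu_i,\nu_i$ on $\R^{d_i}$ for $i\in[k]:=\{1,\dots,k\}$, let
\[
\VMT(\vec\mu,\vec\nu):=\{\,{\rm Law}(X,Y)\ |\ \E[Y|X]=X,\ X_i\sim\mu_i,\ Y_i\sim\nu_i\ \ \forall i\in[k]\,\}.
\]
For a cost $c:\R^{2d}\to\R$ that is integrable under each of these laws, the problem is to
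\begin{equation}\label{VMOT}
\text{maximize / minimize}\quad \E_\pi[c(X,Y)]\quad\text{over}\quad\pi\in\VMT(\vec\mu,\vec\nu).
\end{equation}
The setting of \cite{Lim} is $d_1=\dots=d_k=1$. The setting of \cite{GKL} is $k=1$, in which case we write $\MT(\mu,\nu)$ for the admissible set.

\smallskip
\noindent{\bf Assumption.} Throughout, $\mu_i$ and $\nu_i$ have finite first moments and are in convex order. Hence $\VMT(\vec\mu,\vec\nu)\ne\emptyset$ by Strassen's theorem \cite{St}.
\smallskip

For a finite measure $\pi$ on $\R^d\times\R^d$, we denote its two marginals by $\pi^1,\pi^2$ and its disintegration by $\pi=\pi_x\otimes\pi^1$. We call $\pi$ a \emph{martingale measure} if $\pi_x$ has barycenter $x$ for $\pi^1$-a.e.\ $x$. Lebesgue measure on $\R^m$ is $\cL^m$, and $|\cdot|$ is the Euclidean norm. A norm is \emph{strictly convex} if $\|z+z'\|<\|z\|+\|z'\|$ unless $z,z'$ lie on a common ray from the origin. Our first main result is the following.

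\begin{theorem}\label{main1}
Assume $\mu_i\ll\cL^{d_i}$ for all $i$, and let $c(x,y)=\|x-y\|$ for a strictly convex norm on $\R^d$. Then every maximizer $\pi$ of \eqref{VMOT} satisfies
\[
\supp\pi_x=\Ext\big(\conv(\supp\pi_x)\big)\qquad\text{for $\pi^1$-a.e. }x,
\]
where $\Ext$ denotes the set of extreme points. If the norm is differentiable on $\R^d\setminus\{0\}$, the same holds for the restriction of every minimizer to $\{x\neq y\}$.
\end{theorem}

Lim \cite[Theorems 1.1 and 2.1]{Lim} proved this when all $d_i=1$, assuming differentiability of the norm in both problems. For $k=1$ and the Euclidean norm, the statement is Conjecture 1 of \cite{GKL}. That paper proves the conjecture when $d=2$ and $\nu$ has compact support, and in higher dimensions under extra hypotheses, such as dual attainment or $\supp\pi_x$ having a $d$-dimensional affine hull. To our knowledge the general case has remained open.

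None of the hypotheses of Theorem \ref{main1} can be omitted. For strict convexity this is \cite[Example 2.4]{Lim}. Example \ref{ex1} below shows that differentiability is needed for minimizers, already for two one-dimensional marginals at each maturity. Example \ref{ex2} shows that absolute continuity cannot be replaced by a condition on Hausdorff dimension.

\medskip
The proofs in \cite{GKL,Lim} differentiate an optimizer of the dual problem, and such an optimizer need not exist. Our second main result obtains the resulting identity without one. For a martingale measure $\pi$, let $V_x$ be the linear span of $\supp\pi_x-x$, and let $P_x$ be the orthogonal projection onto $V_x$.

\begin{theorem}\label{main2}
Assume $\mu_i\ll\cL^{d_i}$ for all $i$. Let $c$ be locally Lipschitz and let $\pi$ be a minimizer of \eqref{VMOT}. Let $q:\R^{2d}\to\R^d$ be a Borel map such that, for $\pi$-a.e.\ $(x,y)$,
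\begin{equation}\label{super}
c(x+v,y)\le c(x,y)+q(x,y)\cdot v+o(|v|)\qquad\text{as }v\to0.
\end{equation}
Then for $\pi^1$-a.e.\ $x$, the map $y\mapsto P_x\,q(x,y)$ agrees $\pi_x$-a.e.\ with an affine map. In particular, if $c$ is $C^1$, then $P_x\nabla_xc(x,\cdot)$ is affine on $\supp\pi_x$.
\end{theorem}

The proof uses a single approximate dual optimizer. It has no useful Euclidean Lipschitz bound, but it comes with a convex function. We cover space by regions on which that function is affine up to a bounded error. These regions may be very thin, yet on each of them the dual potential is Lipschitz, up to an affine function, for the norm having that region as unit ball. It is therefore almost affine at most points and most scales, with bounds that do not depend on the approximation. This replaces Rademacher's theorem.

\medskip
\noindent{\bf Further background.} On the line, the optimizers for the distance cost were described in \cite{HN,HK,BJ}. Dual attainment for irreducible one-dimensional marginals is proved in \cite{BNT} for one asset, in \cite{Lim} for several assets, and in \cite{Lim23,CLS} for several assets and periods. A pair of measures on the line has only countably many nontrivial irreducible components, and \cite{Lim} uses this to remove irreducibility from the extreme point theorem.

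In higher dimensions there may be uncountably many components, of any dimension \cite{GKL,DT,OS}. De March \cite{DM1} derived an identity like that of Theorem \ref{main2} for $k=1$, using the duality on components from \cite{DM2}. He assumes that the conditional measures of $\mu$ on the components are absolutely continuous. This follows from $\mu\ll\cL^d$ if the components have dimension $0$, $d-1$ or $d$ \cite{GKL,DM1}. In general the obstacle is the existence of Nikodym-type sets: in $\R^3$ there are disjoint segments whose midpoints fill a set of positive volume \cite{AKP}. Theorem \ref{disint} shows that irreducible components never behave in this way, so that De March's assumption always holds when $\mu\ll\cL^d$. For the faces of a single convex function, the corresponding result is due to Caravenna and Daneri \cite{CD}.

Our two tools are adapted from classical ones. The regions are a version of Macbeath regions \cite{Mac}, and the way we cover by them follows Ewald, Larman and Rogers \cite{ELR}. The estimate on each region is a weak form of Dorronsoro's quantitative differentiation theorem \cite{Dor}. We prove both in the form needed.

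\medskip
Section \ref{m1} deduces a refined form of Theorem \ref{main1} from Theorem \ref{main2} and gives the examples. Section \ref{m2} proves Theorem \ref{main2}, relying on a proposition about convex functions that is established in the appendix. Section \ref{m3} treats the irreducible components.

\section{Extremal structure of optimal martingales -- Theorem \ref{main1}}\label{m1}

We will use the following \emph{restriction principle}. Let $\pi$ be optimal and let $\gamma\le\pi$ be a nonzero martingale measure. If a martingale measure $\gamma'$ has the same $2k$ block marginals as $\gamma$, then $\pi-\gamma+\gamma'\in\VMT(\vec\mu,\vec\nu)$. So $\gamma$, once normalized, is optimal for its own block marginals. Its initial marginals are absolutely continuous if the $\mu_i$ are.

A point of a convex set is \emph{exposed} if it is the unique maximizer of some affine function on that set. Let $D(x):=(x,x)$.

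\begin{theorem}\label{extreme}
Assume $\mu_i\ll\cL^{d_i}$ for all $i$, and let $\|\cdot\|$ be a strictly convex norm. Suppose that either
\begin{enumerate}
\item $\pi$ maximizes $\E\|X-Y\|$ over $\VMT(\vec\mu,\vec\nu)$, and $\tilde\pi:=\pi$; or
\item $\pi$ minimizes it, the norm is differentiable on $\R^d\setminus\{0\}$, and $\tilde\pi:=\pi|_{\{x\ne y\}}$.
\end{enumerate}
Then for $\tilde\pi^1$-a.e.\ $x$, every point of $S_x:=\supp\tilde\pi_x$ is an exposed point of $\conv S_x$, and hence $S_x=\Ext(\conv S_x)$. In case {\rm(2)}, $\pi-\tilde\pi=D_\#(\pi^1\wedge\pi^2)$.

For the Euclidean norm, the following also holds for $\tilde\pi^1$-a.e.\ $x$. If the affine hull of $S_x$ has dimension $r\ge1$, then $S_x$ lies on the boundary of an ellipsoid in this hull, and $|y-x|$ takes at most $2r$ values on $S_x$.
\end{theorem}

\begin{proof}
We assume Theorem \ref{main2}.

\step1 We first identify the diagonal part in case (2). This fact is known \cite{BJ,Lim20,Lim}, and we include a short proof. It suffices to show that $\kappa:=\frac12(\tilde\pi^1\wedge\tilde\pi^2)$ vanishes.

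Define a measure $Q$ on triples $(x,z,y)$ as follows. Its $z$-marginal is $\kappa$. Given $z$, the points $x$ and $y$ are independent, $y$ has law $\tilde\pi_z$, and $x$ has the conditional law under $\tilde\pi$ of the first coordinate given that the second is $z$. The pair marginals $Q^{xz}$ and $Q^{zy}$ are both at most $\frac12\tilde\pi$, and the mean of $y$ given $(x,z)$ is $z$. Therefore
\[
\pi-Q^{xz}-Q^{zy}+Q^{xy}+D_\#\kappa
\]
is a martingale measure with marginals $\pi^1,\pi^2$. Minimality of $\pi$ forces $\|y-x\|=\|y-z\|+\|z-x\|$ for $Q$-a.e.\ triple. Then $y-z$ is a positive multiple of $z-x\neq0$. This is incompatible with $y-z$ having conditional mean zero, unless $\kappa=0$.

\step2 We apply Theorem \ref{main2} to $\tilde\pi$, which we may assume nonzero and normalize. The spaces $V_x$ now refer to $\tilde\pi$. For $z\ne0$, let $p(z)$ be the subgradient of $\|\cdot\|$ at $z$ of least Euclidean length. Then $p$ is Borel, and
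\[
p(z)\cdot z=\|z\|,\qquad |p(z)\cdot v|\le\|v\|\quad\forall v\in\R^d.
\]
In case (2), $q(x,y)=-p(y-x)$ satisfies \eqref{super} for $c=\|x-y\|$ and $y\ne x$. In case (1), $\pi$ is a minimizer for $c=-\|x-y\|$, and $q(x,y)=p(y-x)$ satisfies \eqref{super} for $y\ne x$. On the diagonal we take $q(x,x)=p(v_x)$, where $v_x$ is the first nonzero column of $P_x$, and $q(x,x)=0$ if $V_x=\{0\}$. This also satisfies \eqref{super}.

Fix $x$ at which the conclusion of Theorem \ref{main2} holds and $\tilde\pi_x$ has barycenter $x$. We may assume $V:=V_x\ne\{0\}$. Let $\lambda$ be the law of $z=y-x$ under $\tilde\pi_x$, and let $S=\supp\lambda$. Let $\|\cdot\|_*$ be the norm on $V$ dual to the restriction of $\|\cdot\|$ to $V$. In both cases we obtain an affine map $A:V\to V$ with
\begin{equation}\label{A}
\|A(z)\|_*=1\quad\text{and}\quad A(z)\cdot z=\|z\|
\end{equation}
for $\lambda$-a.e.\ $z$. By continuity, \eqref{A} holds for all $z\in S$.

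\step3 If $\|\xi\|_*=1$, then $\{z\in V\,|\,\xi\cdot z=\|z\|\}$ is a single closed ray, by strict convexity. So for $z\in S$ and $z_0\in V\setminus\{0\}$, \eqref{A} gives
\begin{equation}\label{ray}
A(z)\cdot z_0\le\|z_0\|,\quad\text{with equality only if }z\in[0,\infty)z_0.
\end{equation}
Since $\lambda\ne\delta_0$ has mean zero, it is not concentrated on such a ray. Integrating \eqref{ray} yields
\begin{equation}\label{inside}
A(0)\cdot z_0<\|z_0\|\qquad\forall z_0\in V\setminus\{0\}.
\end{equation}
Thus $\|A(0)\|_*<1$, and in particular $0\notin S$.

Let $z_0\in S$. The affine function $z\mapsto A(z)\cdot z_0$ attains its maximum $\|z_0\|$ over $S$ at $z_0$. By \eqref{ray}, any other maximizer lies on the line $\R z_0$. The function would then be constant on this line, contrary to \eqref{inside}. So $z_0$ is its only maximizer on $S$, and hence on $\conv S$. This shows $S\subset\Ext(\conv S)$, and the reverse inclusion holds for any set.

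\step4 For the Euclidean norm, \eqref{A} reads $Tz+b=z/|z|$ on $S$, where $T$ is linear and $|b|<1$. If $v\in V$ is orthogonal to the range of $T$, then $v\cdot z=(v\cdot b)|z|$ on $S$. Integration gives $v\cdot b=0$, so $v\perp S$ and $v=0$. Thus $T$ is invertible, and $S$ lies on the boundary of the ellipsoid $\{|Tz+b|\le1\}$.

We finish with a degree count of the kind used in \cite{DM1}. For $z\in S$ and $s=1/|z|$ we have $(s-T)z=b$, so $\det(s-T)\,z=\adj(s-T)\,b$. Hence $s$ is a root of
\[
\det(s-T)^2-s^2\,|\adj(s-T)\,b|^2,
\]
a polynomial of degree $2r$ with leading coefficient $1-|b|^2>0$.
\end{proof}

We close the section with the two examples announced in the introduction.

\begin{example}\label{ex1}
Differentiability cannot be dropped in case (2). Let $d=k=2$. For $z=(z_1,z_2)$ write $s(z)=z_2-z_1$. Set
\begin{gather*}
y^+=(1,2),\qquad y^0=(1,0),\qquad y^-=(1,-2),\\
l_+=6z_1+2s,\qquad l_0=4z_1-2s,\qquad l_-=2z_1-3s,\\
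\|z\|:=|s(z)|+\max_{j\in\{+,0,-\}}\Big(|l_j(z)|+\tfrac14\sqrt{z_1^2+s(z)^2/s(y^j)^2}\,\Big).
\end{gather*}
This norm is strictly convex, being a seminorm plus a maximum of strictly convex norms. The triple $(|l_+|,|l_0|,|l_-|)$ equals $(8,2,1)$, $(4,6,5)$, $(0,10,11)$ at $y^+,y^0,y^-$ respectively. At these points the last summand is less than $1$, so near $y^j$ the maximum is attained by the index $j$. Put $N_j(x)=\|y^j-x\|$. For small $a$,
\[
N_j(a,a)=N_j(0)-a\,l_j(1,1)+\tfrac14\big(\sqrt{(1-a)^2+1}-\sqrt2\big).
\]
The numbers $l_j(1,1)$ are $6,4,2$. Hence $\Theta:=\frac12(N_++N_-)-N_0$ satisfies $\Theta(a,a)=\Theta(0)$.

Let $X=(a,a)$ with $a$ uniform on $[0,\varepsilon]$, and let
\[
\pi_x=(1-a)\delta_0+a\big(\tfrac58\delta_{y^+}+\tfrac14\delta_{y^0}+\tfrac18\delta_{y^-}\big).
\]
This defines a martingale measure $\pi$ with no mass on $\{x=y\}$, and $y^0$ is the midpoint of $y^+$ and $y^-$. We show that, for small $\varepsilon$, $\pi$ is a minimizer for its own one-dimensional marginals. Below, $C$ denotes constants independent of $\varepsilon$.

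Every competitor has $X\in[0,\varepsilon]^2$ and $Y\in\Gamma:=\{0,1\}\times\{-2,0,2\}$. Let $F_x(y)=\|y-x\|+\Theta(0)1_{\{y_2=0\}}$, and let $\ell_x$ be the affine function that agrees with $F_x$ at $0,y^+,y^-$. For $x=0$, the value of $F_x-\ell_x$ at $(0,\pm2)$ is $\|y^\pm-y^0\|+\|y^0\|-\|y^\pm\|>0$, so it stays positive for small $x$. Its value at $y^0$ is $\Theta(0)-\Theta(x)\ge-C|s(x)|$. A probability measure $\lambda$ on $\Gamma$ with barycenter $x$ gives mass at most $x_1\le\varepsilon$ to $y^0$. Thus
\[
\int F_x\,d\lambda\ge\ell_x(x)-C\varepsilon|s(x)|,
\]
where
\[
\ell_x(x)=(1-x_1)\big(\Theta(0)+\|x\|\big)+\tfrac{x_1}2(N_++N_-)(x)+\tfrac{x_2}4(N_+-N_-)(x).
\]
Let $\bar x=(x_1,x_1)$. A subgradient of the norm $\|\cdot\|-|s|$ at $(1,1)$ is also one at $\bar x$. So $\|x\|-\|\bar x\|\ge|s(x)|+\beta_0s(x)$ for a constant $\beta_0$. With $\beta=\beta_0+\frac14(N_+-N_-)(0)$, we get
\[
\ell_x(x)\ge\ell_{\bar x}(\bar x)+\beta s(x)+(1-C\varepsilon)|s(x)|.
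\]
For small $\varepsilon$ it follows that $\int F_x\,d\lambda\ge\ell_{\bar x}(\bar x)+\beta(x_2-x_1)$, with equality when $x=(a,a)$ and $\lambda=\pi_x$. The right side is a function of $x_1$ plus a function of $x_2$, and $F_x(y)-\|y-x\|$ depends only on $y_2$. Their expectations are fixed by the marginals, so $\pi$ is a minimizer.
\end{example}

\begin{example}\label{ex2}
Let $k=1$ and $d=2$. Take independent fair bits $b_n$, and set $U=\sum_{n\ge1}2^{-n}b_n$ and $g(U)=\sum_{n\ge1}2^{-n}b_{n^2}$. The law $\mu$ of $X=(U,g(U))$ gives mass at most $2^{-2n+\sqrt n}$ to each dyadic square of side $2^{-n}$. It therefore vanishes on every set of Hausdorff dimension less than $2$.

Let $\nu$ be the law of $Y=X+(0,Z)$, where $Z$ is independent of $X$ and uniform on $[-1,1]$. Under any element of $\MT(\mu,\nu)$, the first coordinates form a bounded martingale with equal marginals, so they coincide. Then $X$ is a fixed function of $Y$, and $\MT(\mu,\nu)$ is a singleton. Its only element is optimal for every cost, yet each $\supp\pi_x$ is a segment.
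\end{example}

\section{A first order condition for VMOT -- Theorem \ref{main2}}\label{m2}

Let $B_r$ be the closed Euclidean ball of radius $r$ about the origin, and write
\[
\Delta_vf(a):=f(a+v)+f(a-v)-2f(a).
\]
Let $\chi$ be a real-valued convex function on $B_4\subset\R^m$. For $a\in B_2$, define
\[
M(a)=M_\chi(a):=\{v\in B_1\ |\ \Delta_v\chi(a)\le1\}.
\]
This is a compact, convex, symmetric neighborhood of $0$. It is thus the unit ball of a norm $\|\cdot\|_a\ge|\cdot|$.

We say that $f:B_4\to\R$ is \emph{controlled by $\chi$} if for each $a\in B_1$ there is an affine function $\ell$ such that $f-\ell$ is $4$-Lipschitz on $a+\frac12M(a)$ for the norm $\|\cdot\|_a$. For such $f$, set
\[
\omega(a,t):=\frac1t\sup_{v\in M(a)}|\Delta_{tv}f(a)|,\qquad a\in B_1,\quad 0<t<\tfrac12.
\]
Then $\omega\le8$. Moreover $\omega(\cdot,t)$ is upper semicontinuous, because $\Delta_{tv}f(a)$ is continuous on the compact set $\{(a,v)\,|\,a\in B_1,\ v\in M(a)\}$.

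The next proposition is proved in the appendix. What matters is that its constants do not depend on $\chi$.

\begin{proposition}\label{key}
Let $\chi$ be a real-valued convex function on $B_4\subset\R^m$.
\begin{enumerate}
\item Every nonempty set $E\subset B_1$ contains finitely many points $a_l$ such that
\[
\sum_l\cL^m(M(a_l))\le68^m\cL^m(B_2),
\]
and such that each $a\in E$ satisfies, for some $l$,
\begin{equation}\label{cover}
a\in a_l+\tfrac14M(a_l)\quad\text{and}\quad M(a)\subset16M(a_l).
\end{equation}
\item For each $\eta>0$ there is a constant $C(m,\eta)$, depending only on $m$ and $\eta$, such that every $f$ controlled by $\chi$ satisfies
\[
\sum_{j\ge6}\cL^m\big(\{a\in B_1\ |\ \omega(a,2^{-j})>\eta\}\big)\le C(m,\eta).
\]
\end{enumerate}
\end{proposition}

From duality we need only the absence of a gap on compact sets. Write $\phi^\oplus(x)=\sum_i\phi_i(x_i)$. Let $K=\prod K_i$ and $\Omega=\prod\Omega_i$ be compact, with $\mu_i(K_i)=\nu_i(\Omega_i)=1$, and let $c$ be continuous on $K\times\Omega$. Then for each $\delta>0$ there are continuous functions $\phi_i,\psi_i$ and $h:K\to\R^d$ with
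\begin{equation}\label{dual}
\begin{gathered}
\phi^\oplus(x)+h(x)\cdot(y-x)\le c(x,y)+\psi^\oplus(y)\quad\text{on }K\times\Omega,\\
\sum_i\Big(\int\phi_i\,d\mu_i-\int\psi_i\,d\nu_i\Big)\ge\min_{\gamma\in\VMT(\vec\mu,\vec\nu)}\int c\,d\gamma-\delta.
\end{gathered}
\end{equation}
This is the minimax theorem on the compact convex set $\cP(K\times\Omega)$ of probability measures, with $\phi_i,\psi_i,h$ as multipliers for the constraints; see \cite{BHP,Z}.

The following lemma reduces matters to compact supports. We write $\Sigma^+$ for the pseudoinverse of a symmetric matrix $\Sigma$. It is a Borel function of $\Sigma$.

\begin{lemma}\label{trunc}
Let $\pi$ be a martingale measure. There are Borel sets $E_n\subset B_n$ and Borel functions $\tau_n:\R^{2d}\to[0,1]$ with the following properties.
\begin{enumerate}
\item $\pi^1$-a.e.\ $x$ belongs to $E_n$ for all large $n$.
\item $\tau_n(x,y)>0$ exactly when $x\in E_n$ and $|y-x|\le n$.
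\item $\tau_n\pi$ is a martingale measure, and for $x\in E_n$ the support of $\tau_n(x,\cdot)\pi_x$ has affine hull $x+V_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $z=y-x$, put
\[
\Sigma_n(x)=\int_{|z|\le n}\frac{zz^{\top}}{1+|z|}\,d\pi_x,\qquad m_n(x)=\int_{|z|\le n}z\,d\pi_x,\qquad\xi_n=\Sigma_n^+m_n.
\]
For a.e.\ $x$, the matrices $\Sigma_n$ increase and have range $V_x$ for large $n$. In particular $P_x$ is a Borel function of $x$. Also $m_n\in V_x$ and $m_n\to0$, so $\xi_n\to0$. Let $E_n$ be the set of such $x\in B_n$ for which $\Sigma_n$ has range $V_x$ and $|\xi_n|\le1$. Set
\[
\tau_n(x,y)=\frac12\Big(1-\frac{\xi_n(x)\cdot z}{1+|z|}\Big)1_{E_n}(x)\,1_{\{|z|\le n\}}.
\]
Then (1) and (2) hold. On $E_n$ we have $\int\tau_nz\,d\pi_x=\frac12(m_n-\Sigma_n\xi_n)=0$. Together with the condition on the range of $\Sigma_n$, this gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
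{\bf Step 1.} We begin with two reductions. By the restriction principle, each nonzero $\tau_n\pi$ is a minimizer after normalization, and it has compact support. Suppose the theorem holds for these measures. For a.e.\ $x$, the affine maps obtained for different large $n$ agree on $x+V_x$, by Lemma \ref{trunc}. The theorem then follows for $\pi$.

After a dilation, we may thus assume $\supp\pi\subset B_1\times B_1$. Let $\Omega_i=B_4\subset\R^{d_i}$ and $\Omega=\prod\Omega_i$. Multiplying $c$ by a positive constant, we may assume that $|c|\le\frac18$ and that $c$ is $1$-Lipschitz on $\Omega\times\Omega$. Then $|q|\le1$ holds $\pi$-a.e.

Next, let $w_0,w_1$ be Borel functions of $(x,y)$, bounded by $\frac12$ in absolute value $\pi$-a.e., such that for a.e.\ $x$,
\[
\int w_0\,d\pi_x=\int w_1\,d\pi_x=0,\qquad\int w_0\,y\,d\pi_x=0.
\]
Put $u(x):=\int w_1\,y\,d\pi_x$, so that $|u|\le\frac12$. We claim that
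\begin{equation}\label{claim}
\Lambda:=\int w_0(x,y)\,q(x,y)\cdot u(x)\,d\pi\ge0.
\end{equation}

This implies the theorem. Indeed, take $w_1=\frac14e\cdot(y-x)$ for a unit vector $e$. Then $u=\frac14\Sigma(x)e$, where $\Sigma(x)$ is the covariance matrix of $\pi_x$. Let $F=q\cdot u$ and $\zeta(x)=\Sigma(x)^+\int F(x,y)(y-x)\,d\pi_x$. The residual
\[
F^\perp:=F-\int F\,d\pi_x-\zeta(x)\cdot(y-x)
\]
is orthogonal in $L^2(\pi_x)$ to all affine functions, and $|F^\perp|\le1+2|\zeta|$. For $w_0=-F^\perp/(2+4|\zeta|)$, \eqref{claim} becomes $\int(F^\perp)^2/(2+4|\zeta|)\,d\pi\le0$. So $q(x,\cdot)\cdot\Sigma(x)e$ agrees $\pi_x$-a.e.\ with an affine function. As $e$ runs through a basis, the vectors $\Sigma(x)e$ span $V_x$. It remains to prove \eqref{claim}.

\step2 We construct controlled potentials. Fix $\delta>0$ and take $\phi_i,\psi_i,h$ as in \eqref{dual}, with $K=\Omega$. For $x,z\in\Omega$, let
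\[
H(x,z):=\inf\Big\{\int\big(c(x,y)+\psi^\oplus(y)\big)d\lambda(y)\ \Big|\ \lambda\in\cP(\Omega)\text{ has barycenter }z\Big\}.
\]
Let $\alpha(x):=H(x,x)$, which is the martingale Legendre transform of \cite{GKL}. By \eqref{dual}, $\phi^\oplus\le\alpha$.

Let $\chi_i$ be the convex envelope of $\psi_i$ on $\Omega_i$, and write $M_i=M_{\chi_i}$. The integral $\int\psi^\oplus d\lambda$ and the barycenter of $\lambda$ depend only on the block marginals of $\lambda$. So the convex envelope of $\psi^\oplus$ is $\chi^\oplus$. We therefore have
\begin{equation}\label{H}
H(x,\cdot)\text{ is convex},\qquad|H(x,z)-\chi^\oplus(z)|\le\tfrac18,\qquad|H(x,z)-H(x',z)|\le|x-x'|.
\end{equation}
As in \cite{Lim}, define successively for $i=1,\dots,k$
\[
f_i(x_i):=\inf_{x_j\in\Omega_j,\ j\ne i}\Big(\alpha(x)-\sum_{j<i}f_j(x_j)-\sum_{j>i}\phi_j(x_j)\Big).
\]
By induction, the $f_i$ are real-valued, $\phi_i\le f_i$, and $f^\oplus\le\alpha$.

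We check that $f_i$ is controlled by $\chi_i$. Fix $a\in B_1\subset\R^{d_i}$ and an affine function $\ell$ supporting $\chi_i$ at $a$. For $v\in M_i(a)$,
\[
0\le(\chi_i-\ell)(a+v)\le\Delta_v\chi_i(a)\le1.
\]
Fix $x$ and the blocks $z_j$, $j\ne i$. By \eqref{H}, the convex function $z_i\mapsto H(x,z)-\ell(z_i)$ has oscillation at most $\frac54$ on $a+M_i(a)$. It is therefore $\frac52$-Lipschitz for $\|\cdot\|_a$ on $a+\frac12M_i(a)$. Now use the last bound in \eqref{H} and $|\cdot|\le\|\cdot\|_a$. They show that $x_i\mapsto\alpha(x)-\ell(x_i)$ is $4$-Lipschitz on that set, whatever the other blocks of $x$ are. Since $\ell$ does not depend on those blocks, the infimum $f_i-\ell$ is $4$-Lipschitz too.

Denote by $\omega_i$ the function $\omega$ associated with $f_i$ and $\chi_i$. Finally, put
\[
G(x):=\int\big(c(x,y)+\psi^\oplus(y)\big)d\pi_x(y)-f^\oplus(x).
\]
Then $G\ge0$, and $\int G\,d\pi^1\le\delta$ by \eqref{dual} and the optimality of $\pi$.

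\step3 We perturb the kernel. For $0<t\le1$, the measures
\[
\lambda^\pm_{x,t}:=\big(1\pm(w_0+tw_1)\big)\pi_x
\]
are probabilities with barycenters $x\pm tu(x)$, and their average is $\pi_x$. Using them in the definition of $\alpha(x\pm tu)$, and recalling $f^\oplus\le\alpha$, we find
\begin{equation}\label{second}
\sum_i\Delta_{tu_i}f_i(x_i)\le2G(x)+R_t(x),
\end{equation}
where
\[
R_t(x):=\sum_\pm\int\big(c(x\pm tu,y)-c(x,y)\big)\,d\lambda^\pm_{x,t}(y).
\]
The function $R_t$ does not depend on $\delta$, and $|R_t|\le t$. By \eqref{super} and Fatou's lemma,
\begin{equation}\label{upper}
\limsup_{t\to0}\frac1t\int R_t\,d\pi^1\le\int\big((1+w_0)-(1-w_0)\big)\,q\cdot u\,d\pi=2\Lambda.
\end{equation}

For a lower bound, apply Jensen's inequality to $\lambda^\pm_{x,1}$ and use \eqref{H}:
\[
\chi^\oplus(x+u)+\chi^\oplus(x-u)\le2\int\psi^\oplus d\pi_x\le2\big(G(x)+f^\oplus(x)+\tfrac18\big)\le2G(x)+2\chi^\oplus(x)+\tfrac12.
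\]
If $G(x)\le\frac14$, this says $\sum_i\Delta_{u_i}\chi_i(x_i)\le1$. Every term is nonnegative, so $u_i(x)\in M_i(x_i)$ for all $i$. For $t<\frac12$, \eqref{second} then gives
\[
\frac{R_t(x)}t\ge-\frac{2G(x)}t-\sum_i\omega_i(x_i,t).
\]
This also holds if $G(x)>\frac14$, since then $2G(x)/t>1$. Integrating, we obtain
\begin{equation}\label{lower}
\frac1t\int R_t\,d\pi^1\ge-\frac{2\delta}t-\sum_i\int\omega_i(\cdot,t)\,d\mu_i.
\end{equation}

\step4 We choose a range of scales first, and $\delta$ afterwards. Let $\eta>0$. By \eqref{upper}, there is an integer $J\ge6$ such that $\frac1t\int R_t\,d\pi^1\le2\Lambda+\eta$ for $t\le2^{-J}$. By absolute continuity, there is $\theta>0$ such that $\cL^{d_i}(E)\le\theta$ implies $\mu_i(E)\le\eta$, for every $i$. Take an integer $n\ge\theta^{-1}\sum_iC(d_i,\eta)$, and carry out Step 2 with $\delta=\eta2^{-J-n}$.

By Proposition \ref{key}(2), one of the $n$ scales $t=2^{-J-1},\dots,2^{-J-n}$ satisfies
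\[
\sum_i\cL^{d_i}\big(\{\omega_i(\cdot,t)>\eta\}\big)\le\theta.
\]
At this scale $\int\omega_i(\cdot,t)\,d\mu_i\le9\eta$, because $\omega_i\le8$. Now \eqref{lower} gives $2\Lambda+\eta\ge-2\eta-9k\eta$. Letting $\eta\to0$ proves \eqref{claim}.
\end{proof}

\section{Further results on the irreducible components}\label{m3}

In this section $k=1$. De March and Touzi \cite[Theorem 2.1]{DT} proved that there is $\hat\pi\in\MT(\mu,\nu)$ such that every $\pi\in\MT(\mu,\nu)$ satisfies
\begin{equation}\label{maximal}
\supp\pi_x\subset\overline{\conv}(\supp\hat\pi_x)\qquad\text{for $\mu$-a.e. }x.
\end{equation}
Moreover, for a suitable version of the kernel, the relative interiors $I(x)$ of the sets on the right contain $x$ and form a partition of $\R^d$. The map $x\mapsto\overline{I(x)}$ is universally measurable into the Polish space of closed convex sets. The sets $I(x)$ are the \emph{irreducible components}.

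Let $\mu_I$ be the conditional law of $X\sim\mu$ given $I(X)=I$, and let $\cH^r$ denote $r$-dimensional Hausdorff measure.

\begin{theorem}\label{disint}
If $\mu\ll\cL^d$, then $\mu_{I(x)}\ll\cH^{\dim I(x)}|_{I(x)}$ for $\mu$-a.e.\ $x$.
\end{theorem}

\begin{proof}
{\bf Step 1.} Suppose the conclusion fails. Let $g_I$ be the image of the standard Gaussian measure under the orthogonal projection onto the affine hull of $I$. Both $g_I$ and $\mu_I$ depend measurably on $I$. By Doob's theorem \cite[V.58]{DeMe}, the density of $g_I$ with respect to $g_I+\mu_I$ has a version that is jointly measurable in $(I,x)$. Let $E$ be the set of $x$ such that this density vanishes at $(I(x),x)$. Then
\[
\mu(E)>0\qquad\text{and}\qquad\cH^{\dim I}(E\cap I)=0\ \text{ for every component }I.
\]

Apply Lemma \ref{trunc} to $\hat\pi$, so that $x+V_x$ is the affine hull of $I(x)$. Fix $N$ with $\mu(E\cap E_N)>0$. Let $\gamma_x$ be the kernel of $\tau_N\hat\pi$ and $\Sigma(x)$ its covariance matrix. After a dilation, $E_N$ and the supports of all $\gamma_x$ lie in $B_1$. By Lusin's theorem, there are $\rho\in(0,1]$ and a compact set $K\subset E\cap E_N$ with $\mu(K)>0$ such that
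\[
x\mapsto P_x\text{ is continuous on }K,\qquad\|\Sigma(x)^+\|_{\rm op}\le\frac1{4\rho}\ \text{ on }K,\qquad{\rm diam}\,K\le\rho.
\]
Let $\gamma$ be the normalized restriction of $\tau_N\hat\pi$ to $K\times\R^d$.

For $x\in K$ and $v\in V_x\cap B_{2\rho}$, the measures
\begin{equation}\label{tilt}
\big(1\pm\Sigma(x)^+v\cdot(y-x)\big)\gamma_x
\end{equation}
are probabilities with barycenters $x\pm v$. Hence $x+(V_x\cap B_{2\rho})\subset\overline{I(x)}$, and so $x+(V_x\cap B_\rho)\subset I(x)$. As ${\rm diam}\,K\le\rho$, it follows that
\begin{equation}\label{null}
\cH^{\dim V_x}\big((K-x)\cap V_x\big)=0\qquad\forall x\in K.
\end{equation}

\step2 We find convex functions whose regions shrink onto the spaces $V_x$. Each element of $\MT(\gamma^1,\gamma^2)$ has a positive multiple that is dominated by an element of $\MT(\mu,\nu)$, as in the restriction principle. By \eqref{maximal}, it is concentrated on $\{y-x\in V_x\}$. So the cost $-n\dist(y-x,V_x)$, which is continuous on $K\times B_4$, has minimal value $0$ over $\MT(\gamma^1,\gamma^2)$.

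Apply \eqref{dual} to this cost with $\delta=2^{-n}$. We obtain $\phi_n,\psi_n,h_n$, and we let $\chi_n$ be the convex envelope of $\psi_n$ on $B_4$. Then
\begin{equation}\label{cone}
\phi_n(x)+h_n(x)\cdot(y-x)+n\dist(y-x,V_x)\le\chi_n(y)\quad\text{on }K\times B_4,
\end{equation}
because the left side is convex in $y$. The function $G_n(x):=\int\chi_n\,d\gamma_x-\phi_n(x)$ is nonnegative, and $\int G_n\,d\gamma^1\le2^{-n}$. So for $\gamma^1$-a.e.\ $x$, we have $G_n(x)\le\frac12$ for all large $n$.

Fix such $x$ and $n$, and note that $\phi_n(x)\le\chi_n(x)\le\phi_n(x)+\frac12$. By \eqref{cone}, $\Delta_v\chi_n(x)\ge2n\dist(v,V_x)-1$ for $v\in B_1$. By Jensen's inequality for the measures \eqref{tilt}, $\Delta_v\chi_n(x)\le2G_n(x)\le1$ for $v\in V_x\cap B_\rho$. Thus $M_n:=M_{\chi_n}$ satisfies
\begin{equation}\label{thin}
V_x\cap B_\rho\ \subset\ M_n(x)\ \subset\ \{v\ |\ \dist(v,V_x)\le1/n\}.
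\end{equation}

\step3 We show that at these points $x$,
\[
\theta_n(x):=\frac{\cL^d\big(K\cap(x+M_n(x))\big)}{\cL^d(M_n(x))}\longrightarrow0.
\]
Write $V=V_x$, $r=\dim V$, $M=M_n(x)$ and $\sigma=\cH^{d-r}(M\cap V^\perp)$. The compact sets
\[
Z_n:=P_x\{v\in K-x\ |\ \dist(v,V)\le1/n\}
\]
decrease to $(K-x)\cap V$, so $\cH^r(Z_n)\to0$ by \eqref{null}. Every section $F$ of $M$ parallel to $V^\perp$ satisfies $\frac12(F-F)\subset M\cap V^\perp$, so $\cH^{d-r}(F)\le2^d\sigma$. By \eqref{thin} and Fubini's theorem, the numerator of $\theta_n(x)$ is at most $2^d\sigma\,\cH^r(Z_n)$. On the other hand, $M$ contains $\frac12(V\cap B_\rho)+\frac12(M\cap V^\perp)$. So the denominator is at least $2^{-d}\sigma\,\cH^r(V\cap B_\rho)$, and $\theta_n(x)\to0$.

\step4 Let $\varepsilon>0$, and apply Proposition \ref{key}(1) to $\chi_n$ and the set $\{x\in K\,|\,\theta_n(x)\le\varepsilon\}$. This set is contained in a compact set of measure at most
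\[
\sum_l\cL^d\big(K\cap(a_l+M_n(a_l))\big)\le\varepsilon\,68^d\cL^d(B_2).
\]
By Fatou's lemma, the lower limit of these compact sets obeys the same bound, and it contains $\{x\in K\,|\,\theta_n(x)\to0\}$. As $\varepsilon$ is arbitrary, the latter set is Lebesgue null. By Step 3 it has full $\gamma^1$-measure. This contradicts $\gamma^1\ll\mu\ll\cL^d$.
\end{proof}

\appendix
\section{Covering and differentiation along convex potentials}

\begin{proof}[Proof of Proposition \ref{key}]
{\bf Step 1.} We first show that, for $a,a'\in B_2$,
\begin{equation}\label{slow}
a'-a\in\tfrac12M(a)\quad\Longrightarrow\quad M(a)\subset4M(a').
\end{equation}
Subtracting an affine function, we may assume $\chi\ge0=\chi(a)$. Then $\chi\le1$ on $a+M(a)$. If $v\in\frac12M(a)$, then $a'\pm v\in a+M(a)$, so $\Delta_v\chi(a')\le2$. The function $v\mapsto\Delta_v\chi(a')$ is convex and vanishes at $0$. Hence $v/2\in M(a')$, which proves \eqref{slow}.

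\step2 We prove (1). As $\chi$ is Lipschitz on $B_3$, all the sets $M(a)$ contain a common ball about $0$. So there is a finite maximal family of points $a_l\in E$ for which the sets $a_l+\frac1{68}M(a_l)$ are pairwise disjoint. These sets lie in $B_2$, which gives the volume bound.

Let $a\in E$. By maximality, $a+\frac1{68}M(a)$ meets some $a_l+\frac1{68}M(a_l)$, say at $z\in B_2$. By \eqref{slow}, both $M(a)$ and $M(a_l)$ lie in $4M(z)$. In particular $a_l-z\in\frac1{17}M(z)$, and \eqref{slow} gives $M(z)\subset4M(a_l)$. Hence $M(a)\subset16M(a_l)$, and $a-a_l\in\frac{16+1}{68}M(a_l)=\frac14M(a_l)$.

\step3 We estimate second differences on one region. Apply (1) with $E=B_1$. Fix $l$, and write $M=M(a_l)$ and $\|\cdot\|=\|\cdot\|_{a_l}$. Choose an affine function $\ell$ such that $f-\ell$ is $4$-Lipschitz on $a_l+\frac12M$ and vanishes at $a_l$. Extend $f-\ell$ from this set to a $4$-Lipschitz function on $\R^m$, and truncate it between $\pm4\max(1-\|\cdot-a_l\|,0)$. The resulting function $g$ is $4$-Lipschitz, equals $f-\ell$ on $a_l+\frac12M$, and vanishes outside $a_l+M$.

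For $w\in16M$, let $D_t:=(g(\cdot+tw)-g)/t$. Then $|D_t|\le64$, and $D_t$ vanishes outside a set of measure $2\cL^m(M)$. So $\int D_t^2\le2^{13}\cL^m(M)$. We also have
\[
D_t(\cdot+tw)+D_t=2D_{2t},\qquad D_t(\cdot+tw)-D_t=t^{-1}\Delta_{tw}g(\cdot+tw).
\]
The parallelogram law gives $\int(t^{-1}\Delta_{tw}g)^2=4\int D_t^2-4\int D_{2t}^2$. These terms telescope over dyadic $t$, so
\begin{equation}\label{square}
\sum_{j\ge6}\int_{\R^m}\big(2^j\Delta_{2^{-j}w}\,g\big)^2\le2^{15}\cL^m(M).
\end{equation}

\step4 We prove (2). By volume comparison, there is a set $W\subset16M$ of at most $(1+512/\eta)^m$ points such that every point of $16M$ is within $\|\cdot\|$-distance $\eta/16$ of $W$.

Suppose $a$ satisfies \eqref{cover} for our index $l$, and $\omega(a,t)>\eta$ for some $t\le2^{-6}$. Then $|\Delta_{tv}f(a)|>t\eta$ for some $v\in16M$. The points $a$ and $a\pm tv$ lie in $a_l+\frac12M$, so $\Delta_{tv}f(a)=\Delta_{tv}g(a)$. Replacing $v$ by a nearest point $w\in W$ changes the latter quantity by at most $t\eta/2$. Hence $|\Delta_{tw}g(a)|>t\eta/2$.

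By \eqref{square} and Chebyshev's inequality, the points satisfying \eqref{cover} for the index $l$ contribute at most
\[
2^{17}\eta^{-2}(1+512/\eta)^m\,\cL^m(M(a_l))
\]
to the sum in (2). Summing over $l$ and using the volume bound in (1) completes the proof.
\end{proof}

\end{document}
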